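\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ft}{\tilde{\mathcal{F}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Ei}{E_{\mathrm{inv}}}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\cs}{CS}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Residue-type indices and the local Brunella alternative}
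\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local form of Brunella's alternative predicts that, if a germ of codimension one holomorphic foliation at $(\C^3,0)$ has no invariant surface, then every leaf close to the origin contains a germ of curve through the origin. We disprove this conjecture by an algebraic example. We also prove a corrected version for all germs, with no assumption on saddle-nodes or on the reduction of singularities: the leaves containing no such curve have density zero at the origin, and they can approach it only if some singular curve is nodal or dicritical. The main tool is a minimum principle for Camacho-Sad residues.
\end{abstract}

\maketitle

\section{Introduction}

In 1992 F. Cano and D. Cerveau \cite{CC} carried the separatrix theorem of Camacho and Sad \cite{CS} over to dimension three:

\begin{theorem*}
A non-dicritical germ of codimension one holomorphic foliation at $(\C^3,0)$ leaves invariant a germ of analytic surface.
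\end{theorem*}

Some hypothesis is needed, as shown by the cone over one of Jouanolou's foliations of $\PP^2$ without invariant algebraic curves \cite{J}. The leaves of a cone, however, are unions of lines through the origin. M. Brunella conjectured that, in a similar way, a codimension one foliation of $\PP^3$ either has an invariant algebraic surface or has its leaves covered by algebraic curves (see \cite{Ce}).

This article is about the local form of the alternative. Let $\F$ be a foliation on a neighborhood $U$ of $0\in\C^3$. We call a leaf $L$ \emph{pointed} if $L\cup\{0\}$ contains a germ of analytic curve at $0$. The following statement is due to F. Cano and M. Ravara-Vago \cite{CR}. Since it concerns germs, $U$ may be arbitrarily small.

\begin{conjecture*}[Local Brunella alternative]
If a germ of codimension one holomorphic foliation at $(\C^3,0)$ has no germ of invariant analytic surface, then all regular points close to the origin lie on pointed leaves.
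\end{conjecture*}

The known cases exclude saddle-nodes and restrict the reduction of singularities. Cano, Ravara-Vago and Soares \cite{CRS} treated reductions without \emph{nodal components}, which are three-dimensional versions of the nodal separators of Mar\'{\i}n and Mattei \cite{MaM}. The article \cite{CR} treats reductions whose centers are points and curves of equireduction. Both depend on a control of Camacho-Sad indices along the successive blow-ups. In the plane, Fern\'andez-P\'erez and Mol \cite{FM} showed how index formulas first obtained without saddle-nodes \cite{B} extend to arbitrary foliations. Here we remove all restrictions in the three-dimensional problem.

A \emph{node} is a plane singularity whose eigenvalues have a positive irrational ratio. We say that a curve of $\sing(\F)$ is \emph{nodal} if the reduction of singularities produces a node over its generic point, and \emph{dicritical} if it produces there a non-invariant exceptional component (Definition \ref{def-nodal}). Our first result is:

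\begin{maintheorem}\label{thmI}
Let $\F$ be a codimension one holomorphic foliation on a neighborhood $U$ of $0\in\C^3$, with no germ of invariant analytic surface at $0$. Let $\mathcal N$ be the union of its non-pointed leaves.
\begin{enumerate}[\rm (i)]
\item The limit directions of $\mathcal N$ at $0$ lie on an algebraic curve of $\PP^2$. In particular, the pointed leaves have density one at $0$.
\item If no singular curve through $0$ is nodal, then $\mathcal N$ has measure zero near $0$.
\item If no singular curve through $0$ is nodal or dicritical, then $\mathcal N$ is empty near $0$, and the conjecture holds for $\F$.
\end{enumerate}
\end{maintheorem}

A statement like (iii) was obtained in \cite{CRS} for the class of ``relatively isolated'' foliations without saddle-nodes. Our second result shows that nodal curves are a real obstruction.

\begin{maintheorem}\label{thmII}
The conjecture is false. There exist a foliation $\F$ defined by a polynomial $1$-form on $\C^3$, a ball $U$ centered at $0$ and an irrational number $\lambda\in(1,2)$ such that:
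\begin{enumerate}[\rm (i)]
\item $\F$ has no germ of invariant analytic surface at $0$;
\item no leaf of $\F|_U$ meeting the open set $\{|x|^\lambda<|y|<2|x|^\lambda\}$ is pointed.
\end{enumerate}
\end{maintheorem}

Hence the hypothesis on nodal curves cannot be removed from (ii) or (iii) in Theorem \ref{thmI}. We do not know whether dicritical curves must be excluded in (iii). The example is a rational pull-back from $\PP^2$, so it is consistent with the global conjecture.

From \cite{CRS,CR} we take the plan of pushing leaves towards compact dicritical components along partial separatrices. Saddle-nodes are handled through the plane results of Camacho and Rosas \cite{CaR}. The main new step in Theorem \ref{thmI} is a minimum principle for residues along nodal curves (Lemma \ref{minimum}), which takes the place of an induction on blow-ups.

Section \ref{sec-basic} recalls the reduction of singularities, and section \ref{sec-plane} gathers what we need on indices and invariant sets in dimension two. In section \ref{sec-closure} we show that the non-pointed leaves accumulate only on nodal curves. Theorem \ref{thmI} is proved in section \ref{sec-proof}. Section \ref{sec-example}, which can be read independently, contains the example.

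\section{Basic definitions and notation}\label{sec-basic}

Foliations are defined by $1$-forms whose zeros have codimension at least two, and leaves are taken in the regular locus. A set is \emph{invariant} if its regular points form a union of leaves. The closure of an invariant set is invariant.

For plane foliations we follow the conventions of \cite{FM}. At a reduced non-degenerate singularity, the Camacho-Sad indices of the two separatrices are inverse to each other, and they are real and positive exactly when the singularity is a node. The strong separatrix of a saddle-node is analytic and has index zero. The indices along a smooth compact invariant curve add up to its self-intersection \cite{CS}.

Let now $\F$ be a germ at $(\C^3,0)$, defined by a $1$-form $\omega$. We blow up the origin and then apply Cano's theorem \cite{C}. This gives a \emph{reduction of singularities} $\pi:M\to(\C^3,0)$, a composition of blow-ups with smooth invariant centers. Its exceptional divisor $E$ has simple normal crossings, and $\pi^{-1}(0)$ is the union of the compact components of $E$. Put $\Ft=\pi^*\F$. We write $\Ei$ for the union of the invariant components of $E$ and call the other components \emph{dicritical}.

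At each point of $M$ there are an integer $\tau\in\{1,2,3\}$, the \emph{dimensional type}, and formal coordinates in which $\Ft$ is given by one of the forms
\begin{gather}
\sum_{i=1}^{\tau}\lambda_i\frac{dx_i}{x_i}, \tag{A}\\
\sum_{i=1}^{k}p_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{i=2}^{\tau}\lambda_i\frac{dx_i}{x_i}. \tag{B}
\end{gather}
In (A), no non-trivial combination of the $\lambda_i$ with non-negative integer coefficients vanishes. In (B) the same holds for $\lambda_{k+1},\dots,\lambda_\tau$, the $p_i$ are positive integers, $1\le k\le\tau$, and $\psi\neq0$ vanishes at $0$. The components of $\Ei$ through the point are $\tau$ or $\tau-1$ of the surfaces $\{x_i=0\}$ with $i\le\tau$. The dicritical ones are among those with $i>\tau$. In particular, $\sing(\Ft)\subset\Ei$.

Points of type $1$ are regular. At a point of type $2$, the foliation is analytically the product of a reduced plane singularity and a disc. At a point of type $3$, the singular set consists of three smooth curves, the \emph{axes}, whose other points have type $2$. Blowing up a curve of intersection of two invariant components gives a new reduction, and the new component is invariant \cite{CC,C}.

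We work over a neighborhood $U$ so small that every component of $E$ and of $\sing(\Ft)$ meets $\pi^{-1}(0)$. A \emph{trace curve} is a component of $\sing(\Ft)$ lying in just one component of $\Ei$. We use the following extension result \cite[Part IV]{CC}. It is the local step in the proof of the Cano-Cerveau theorem, and it is valid in the presence of dicritical components (see also \cite{CR}).

\begin{proposition}\label{partial}
Let $T$ be a connected component of the union of the trace curves. Suppose that through some point of $T$ there passes a germ of invariant analytic surface not contained in $E$. Then it extends to a germ $S_T$ of smooth invariant analytic surface along $T$, having normal crossings with $E$, with $S_T\cap\Ei=T$.
\end{proposition}

The surfaces $S_T$ are called \emph{partial separatrices}. Note that $S_T\setminus T$ lies in a single leaf of $\Ft$.

\begin{definition}\label{def-nodal}
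A component of $\sing(\Ft)$ is \emph{nodal} if its transversal type at a generic point is a node. A curve in $(\C^3,0)$ is \emph{nodal} if it is the image of a nodal component of $\sing(\Ft)$, and \emph{dicritical} if it is the image of a dicritical component of $E$.
\end{definition}

Curves of both kinds lie in $\sing(\F)$, because the centers are invariant and $\F$ has a holomorphic first integral near each regular point.

\section{Indices and invariant sets in dimension two}\label{sec-plane}

The results of this section are essentially contained in \cite{CaR}; see also \cite{MM} for Lemma \ref{plane-local} and \cite{T,ORV} for Lemma \ref{plane-index}. We prove them in the form that we need.

\begin{lemma}\label{plane-local}
Consider a reduced singularity at $(\C^2,0)$ which is not a node. Let $B$ be a separatrix, the strong one in the saddle-node case. Let $J$ be a closed invariant set having $0$ as a non-isolated point. If $B\not\subset J$, then the other separatrix is analytic and coincides with the germ of $J$.
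\end{lemma}

\begin{proof}
In suitable analytic coordinates, $B=\{x=0\}$ and the foliation is given by
\[
x^{k+1}\frac{dy}{dx}=\lambda y+g(x,y),\qquad \lambda\ne0,\quad g(0)=\partial_yg(0)=0,
\]
where either $k\geq1$, or $k=0$ and $\lambda\notin\R_{>0}$. There are $\delta>0$ and a path $x\to0$, a segment or a logarithmic spiral, along which
\[
\re\left(\lambda\,dx/x^{k+1}\right)\ge\delta\left|dx/x^{k+1}\right|.
\]
Fix a bidisc of radius $r$ on which $|\partial_yg|\le\delta/2$. Two distinct solutions that stay in it along the path would satisfy $d\log|y_1-y_2|\ge\frac\delta2|dx/x^{k+1}|$, and their difference would be unbounded. So at most one solution stays in it.

Since $J\cap B=\{0\}$, the set $J$ misses $\{|x|\le\epsilon,\ |y|=r\}$ for small $\epsilon$. Thus every path in $\{0<|x|<\epsilon\}$ lifts to the leaves of $J\cap\{|y|<r\}$, and this set has exactly one point over each such $x$. It is the graph of a bounded holomorphic function, which extends to a separatrix.
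\end{proof}

In the next two statements, $Y\to(\C^2,0)$ is a composition of point blow-ups and $\HH$ is a foliation on $Y$. We let $\D$ be a union of invariant exceptional curves on which all singularities of $\HH$ are reduced.

\begin{lemma}\label{plane-index}
If $\D$ is connected, it has a smooth point $p$ with $\re\cs_p(\HH,\D)<0$.
\end{lemma}

\begin{proof}
The dual graph of $\D=\bigcup D_i$ is a tree. Choose a root and define recursively $d_i=D_i^2-\sum_j1/d_j$, where $j$ runs over the children of $i$. These numbers are the pivots of a negative definite matrix, so $d_i<0$. Let $c_i$ be the index of $D_i$ at the point where it meets its parent, and put $c_i=0$ for the root.

Assume that the lemma fails. We show by induction that $\re c_i\le d_i$, which is absurd for the root. If $j$ is a child of $i$, then $\re c_j\le d_j<0$. The index of $D_i$ at $D_i\cap D_j$ is therefore $1/c_j$ or, for a saddle-node, $0$. In both cases its real part is at least $1/d_j$. The Camacho-Sad formula on $D_i$ gives $\re c_i\le D_i^2-\sum_j1/d_j=d_i$.
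\end{proof}

\begin{proposition}\label{plane-main}
Let $K\subset Y$ be an invariant set disjoint from $\D$. If $\overline K$ contains a component of $\D$, then it contains an analytic separatrix, not lying in $\D$, of some singular point of $\HH$ on $\D$.
\end{proposition}

\begin{proof}
Let $\D'$ be a connected component of the union of those components of $\D$ that lie in $\overline K$. Let $p\in\D'$ be given by Lemma \ref{plane-index}. The point $p$ is singular, it is not a node, and $\D'$ is not the strong separatrix of a saddle-node at $p$. So Lemma \ref{plane-local} applies to the separatrix $B$ transverse to $\D'$. The germ of $\overline K$ at $p$ is strictly larger than that of $\D'$, hence $B\subset\overline K$. By the choice of $\D'$, we have $B\not\subset\D$.
\end{proof}

\section{The closure of the non-pointed leaves}\label{sec-closure}

In this section and in the next one, $\F$ has no germ of invariant analytic surface at $0$. Shrinking $U$ can only turn pointed leaves into non-pointed ones, so it is enough to prove Theorem \ref{thmI} for $U$ as in section \ref{sec-basic}.

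Let $\Pt\subset M$ be the union of the leaves of $\Ft$ that meet a compact dicritical component. It is open, because leaves cross these components transversally. Let $K$ be the union of the leaves contained neither in $\Pt$ nor in $E$, and put
\[
I=\overline K.
\]
This is a closed invariant set, disjoint from $\Pt$. A leaf of $\Pt$ that does not lie in $E$ contains a disc meeting $E$ only at a point of $\pi^{-1}(0)$, and so it corresponds to a pointed leaf of $\F$. Since $\pi$ is proper, it follows that
\begin{equation}\label{inclusion}
\mathcal N\subset\pi(I).
\end{equation}

\begin{lemma}\label{curves}
Let $\sigma:(\C,0)\to M$ be a germ of curve tangent to $\Ft$ and not contained in $E$, with $\sigma(0)\in\pi^{-1}(0)$. Then $\sigma(t)\in\Pt$ for $t\ne0$. In particular, $S_T\setminus T\subset\Pt$ for every partial separatrix $S_T$.
\end{lemma}

\begin{proof}
Put $p=\sigma(0)$. If $p$ is regular, then $p\notin\Ei$, so $p$ lies on a compact dicritical component and we are done.

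Suppose that $p$ has type $2$. In the local product structure, $\sigma$ projects onto a separatrix. Hence $\sigma$ lies in an invariant analytic surface not contained in $E$, which extends to a partial separatrix $S_T$. If $T$ met no compact dicritical component, then $S_T\cap\pi^{-1}(0)=T\cap\pi^{-1}(0)$ would be compact. Then $S_T$ would be closed in a neighborhood of $\pi^{-1}(0)$, and $\pi(S_T)$ would be an invariant analytic surface by Remmert's theorem. So $T$ meets a compact dicritical component $D$. The curve $S_T\cap D$ contains regular points, and therefore $S_T\setminus T\subset\Pt$.

Suppose that $p$ has type $3$. If no coordinate $x_i$ vanished on $\sigma$, the pull-back of (A) or (B) by $\sigma$ would have a non-zero residue. So one of the surfaces $\{x_i=0\}$ contains $\sigma$, and exactly two components of $E$ pass through $p$. We blow up their intersection, and repeat as long as the lift of $\sigma$ passes through two components. The intersection numbers of $\sigma$ with these components follow Euclid's algorithm, so the process stops at a point of type at most $2$. No dicritical component has been created, and the previous cases apply.

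For the last assertion, take a curve in $S_T$ through a point of $T\cap\pi^{-1}(0)$.
\end{proof}

\begin{lemma}\label{no-components}
We have $I\cap\Ei\subset\sing(\Ft)$.
\end{lemma}

\begin{proof}
Otherwise $I$ contains a whole component $A$ of $\Ei$, since the regular points of $A$ form a leaf.

Assume first that $A$ is compact. Take a disc $\tilde\gamma$ transverse to $A$ at a generic point, and put $\gamma=\pi\circ\tilde\gamma$. Then $\tilde\gamma(t)\in K$ for a sequence $t\to0$. For a generic vector $e\in\C^3$, the map
\[
\rho:(\C^2,0)\to(\C^3,0),\qquad \rho(t,w)=\gamma(t)+we,
\]
satisfies $\rho^{-1}(\pi(E))=\{0\}$, because $\pi(E)$ has dimension at most one and does not contain $\gamma$. Also $\rho^*\omega\ne0$. Choose blow-ups $Y\to(\C^2,0)$ which reduce the singularities of $\rho^*\F$ and for which $\rho$ lifts to $\tilde\rho:Y\to M$. Let $\D$ be the union of the invariant exceptional curves.

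The set $\tilde\rho^{-1}(K)$ is invariant and disjoint from $\D$. It accumulates at the point where the transform of $\{w=0\}$ meets the exceptional divisor. There, a local equation of $A$ which is a first integral of $\Ft$ pulls back to a submersion vanishing on the exceptional divisor. So this point is regular and lies on $\D$, and Proposition \ref{plane-main} applies. The image under $\tilde\rho$ of the resulting separatrix is contained in $I$ and satisfies the hypotheses of Lemma \ref{curves}. This contradicts $I\cap\Pt=\emptyset$.

Assume now that $\pi(A)$ is a curve. Let $Y$ be the preimage of a small plane transverse to this curve at a generic point. It is obtained from the plane by point blow-ups, and it is transverse to the components of $E$ and of $\sing(\Ft)$. Apply Proposition \ref{plane-main} to $K\cap Y$, with $\D=\Ei\cap Y$. By the product structure at points of type $2$, the set $I$ contains a germ of invariant surface, not lying in $E$, through a point of a trace curve. By Proposition \ref{partial} and Lemma \ref{curves} this surface meets $\Pt$, which is again a contradiction.
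\end{proof}

We can now describe $I$ near $\pi^{-1}(0)$.

\begin{proposition}\label{structure}
The set $N=I\cap\sing(\Ft)$ is a union of nodal curves. It contains $I\cap\pi^{-1}(0)$ and meets no compact dicritical component. Moreover, at every point $p\in N$:
\begin{enumerate}[\rm (a)]
\item if $p$ has type $3$, exactly two of the axes lie in $N$;
\item in suitable analytic coordinates, $\Ft$ is given by $\eta=\sum_{i\le\tau}\lambda_i\,dx_i/x_i$, with $\lambda_i\in\R\setminus\{0\}$;
\item off the surfaces $\{x_i=0\}$, $i\le\tau$, we have $I=h^{-1}(Q)$, where $h=\sum_{i\le\tau}\lambda_i\log|x_i|$ and $Q\subset\R$ is compact and non-empty.
\end{enumerate}
\end{proposition}

\begin{proof}
A point of a compact dicritical component has type at most $2$, and all leaves near it cross that component. So it is not in $I$. Together with Lemma \ref{no-components}, this gives $I\cap\pi^{-1}(0)\subset N$. Lemmas \ref{curves} and \ref{no-components} also show the following:
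\begin{equation}\label{star}
\parbox{0.82\textwidth}{an invariant analytic surface through a singular point of $\Ft$ meets $I$ only at singular points.}
\end{equation}

Let $p\in N$ have type $2$. Near $p$, the set $I$ is the product of a disc and a closed invariant plane set, which accumulates at the origin and contains no separatrix. By Lemma \ref{plane-local}, the plane singularity is a node. By connectedness, the whole singular curve through $p$ lies in $N$. Poincar\'e's linearization theorem gives (b).

Let $p\in N$ have type $3$. We claim that each analytic invariant surface $\{x_i=0\}$ contains an axis lying in $N$. Choose analytic coordinates $(x_i,y,z)$ in which the axis transverse to this surface is $\{y=z=0\}$. Fix a small $r>0$ and let $m\in K$ be close to $p$, so that $x_i(m)\neq0$. Consider the maximum of $|y|^2+|z|^2$ on
\[
I\cap\{x_i=x_i(m),\ |y|^2+|z|^2\le r^2\}.
\]
It is positive, hence it is attained at a regular point. The leaf through this point cuts $\{x_i=x_i(m)\}$ in a set of positive dimension, so the maximum equals $r^2$. Letting $m\to p$, we find a point of $I\cap\{x_i=0\}$ other than $p$. By \eqref{star} it lies on an axis, and the claim follows.

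At least two of the three surfaces lie in $E$, so some axis lies in $N$ and is nodal. Observe that in case (B) an axis $\{x_i=x_j=0\}$ with $i\le k$ is a resonant saddle or a saddle-node. Thus (B) has a nodal axis only if $k=1$. This axis is then $\{x_2=x_3=0\}$, and $\{x_1=0\}$ is the strong separatrix along the other two. In case (A) all axes are non-degenerate. In either case, each of the three surfaces is analytic at the generic point of some axis, and hence at $p$ by Proposition \ref{partial}.

Applying the claim to all three surfaces, we obtain two nodal axes in $N$. So we are in case (A). After renumbering, $\alpha=-\lambda_2/\lambda_1$ and $\beta=-\lambda_3/\lambda_1$ are positive and irrational. Since $\lambda_2/\lambda_3>0$, the third axis is not nodal, which proves (a).

In analytic coordinates, $\Ft$ is now given by $\sum r_i\,dx_i/x_i$, where the $r_i$ are units with $r_i(p)=\lambda_i$. The tangent fields
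\[
V_j=x_j\partial_{x_j}-(r_j/r_1)\,x_1\partial_{x_1},\qquad j=2,3,
\]
commute by integrability. For generic $s>0$, the eigenvalues $\alpha+s\beta$, $1$, $s$ of $V_2+sV_3$ are positive, distinct and non-resonant. Poincar\'e's theorem linearizes this field, and then also $V_2$ and $V_3$. This proves (b).

Finally, in the linear models one ratio of residues is irrational, so each leaf off the coordinate surfaces is dense in a level set of $h$. Thus $I=h^{-1}(Q)$ there, with $Q$ closed and non-empty. If $Q$ were unbounded, $I$ would contain a coordinate surface, against \eqref{star}.
\end{proof}

\section{Proof of Theorem \ref{thmI}}\label{sec-proof}

At a point of $N$ there is no non-constant meromorphic first integral. The closed form $\eta$ of Proposition \ref{structure} is therefore unique up to a real constant factor.

Let $C\subset N$ be a compact irreducible curve. Near $C$ there are two invariant surfaces $A_1$ and $A_2$ containing $C$, at least one of which lies in $E$. There is also one invariant surface $A_k$, $k\geq3$, transverse to $C$ at each point of type $3$. Fix residues $\lambda_1,\lambda_2$ along $A_1,A_2$. They have opposite signs and are linearly independent over $\Q$. With this normalization the local forms glue to a closed logarithmic form $\eta$ near $C$. Denote its divisor of residues by $\Lambda=\sum\lambda_kA_k$.

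Near $N$, let $Z$ be the sum of the zero divisor of $\pi^*\omega$, which is supported on $E$, and of all the invariant surfaces through points of $N$.

\begin{lemma}\label{indices}
We have $\Lambda\cdot C=0$ and $Z\cdot C=0$.
\end{lemma}

\begin{proof}
The divisor of residues of a closed logarithmic form has zero class in cohomology with complex coefficients. This gives the first equality, which is the Camacho-Sad formula for $A_1$ evaluated on $C$. Next, we can write $\pi^*\omega=\varphi\,\eta$ near $C$, and $Z$ is the divisor of the function $\varphi$.
\end{proof}

Let $D$ be a real divisor near $C$, supported on the surfaces $A_k$ and on dicritical components. Let $d_k$ be the coefficient of $A_k$, and put
\[
v_C(D)=|\lambda_2|\,d_1+|\lambda_1|\,d_2 .
\]
The sign of $v_C(D)$ and the ratios $v_C(D)/v_C(D')$ do not depend on the normalization of $\eta$. If another curve $C'\subset N$ meets $C$, the same formula defines $v_{C'}(D)$ at each point of intersection. Note that $v_C(\Lambda)=v_{C'}(\Lambda)=0$.

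\begin{lemma}\label{minimum}
Suppose that $v_C(D)=0$, that $v_{C'}(D)\ge0$ wherever a curve $C'\subset N$ meets $C$, and that the dicritical components meeting $C$ have non-negative coefficients in $D$. Then $D\cdot C\ge0$.
\end{lemma}

\begin{proof}
Adding a multiple of $\Lambda$ to $D$ changes neither the hypotheses nor $D\cdot C$. Since $v_C(D)=0$, we may thus assume that $d_1=d_2=0$. For $k\ge3$, Proposition \ref{structure}(a) shows that $A_k$ cuts $A_1$ or $A_2$ along a curve $C'\subset N$. The inequality $v_{C'}(D)\ge0$ then reads $d_k\ge0$. So $D$ is effective and its support does not contain $C$.
\end{proof}

We need one more invariant. Once $\eta$ is fixed at a point of $N$, the function $h$ is determined up to an additive constant. We call the diameter of the set $Q$ the \emph{width} of $I$ with respect to $\eta$. Every level set of $h$ accumulates at all nearby points of $N$, so the width is locally constant along $N$. It is multiplied by $|c|$ when $\eta$ is multiplied by $c$. Therefore, on each connected component of $N$, it is either everywhere zero or everywhere positive.

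\begin{proposition}\label{compact}
Let $N_0$ be a compact connected component of $N$. Then $N_0$ meets a dicritical component, and $I$ has width zero along $N_0$.
\end{proposition}

\begin{proof}
As $\pi$ is a composition of blow-ups, there is a divisor $R$ with support $E$ and positive coefficients such that $-R$ is $\pi$-ample. For every irreducible curve $C\subset N_0$ we have
\[
R\cdot C<0,\qquad v_C(R)>0,\qquad v_C(Z)>0.
\]

Suppose that $N_0$ meets no dicritical component. Choose $C\subset N_0$ minimizing $v_C(R)/v_C(Z)$, and let $t$ be the minimum. Lemma \ref{minimum} applies to $D=R-tZ$ and gives $D\cdot C\ge0$. But $D\cdot C=R\cdot C<0$ by Lemma \ref{indices}, a contradiction.

Suppose that the width is positive. Normalize $\eta$ at every point of $N_0$ so that the width is $1$. Then $\Lambda$ is well defined along $N_0$, up to a local choice of sign. For a $\Q$-linear map $\theta:\R\to\R$, put $\Lambda^\theta=\sum\theta(\lambda_k)A_k$. Since the numbers $A_k\cdot C$ are integers,
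\[
\Lambda^\theta\cdot C=\theta(\Lambda\cdot C)=0
\]
for all $C\subset N_0$. Choose $\theta$ with $\theta(\lambda_1)=1$ and $\theta(\lambda_2)=0$ on one of these curves. Then
\[
t=\max_{C\subset N_0}\frac{|v_C(\Lambda^\theta)|}{v_C(R)}>0 .
\]
Near a curve $C$ realizing the maximum, choose the sign of $\Lambda$ so that $v_C(\Lambda^\theta)>0$. The divisor $D=tR-\Lambda^\theta$ satisfies the hypotheses of Lemma \ref{minimum}, because dicritical components do not occur in $\Lambda^\theta$. But $D\cdot C=t\,R\cdot C<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmI}]
The map $\pi$ factors through the blow-up of the origin. By \eqref{inclusion} and Proposition \ref{structure}, the limit directions of $\mathcal N$ lie in the image in $\PP^2$ of $N\cap\pi^{-1}(0)$. This is a compact analytic set of dimension at most one, which proves (i).

Assume that no singular curve of $\F$ is nodal. Then all curves of $N$ are compact, and $I$ has width zero along $N$ by Proposition \ref{compact}. Near each point of $I\cap\pi^{-1}(0)$, the set $I$ is thus the closure of a single level set of $h$. This proves (ii).

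Assume moreover that no singular curve is dicritical. Then all dicritical components are compact, and $N$ meets none of them. By Proposition \ref{compact}, $N$ is empty. So the closed set $\pi(I)$ does not contain $0$, which proves (iii).
\end{proof}

\section{A counterexample}\label{sec-example}

We use homogeneous coordinates $[X:Y:W]$ on $\PP^2$, and write $(X,Y)$ for the affine coordinates centered at $q=[0:0:1]$.

\begin{lemma}\label{target}
There exist a foliation $\G$ of $\PP^2$ without invariant algebraic curves, an irrational number $\lambda\in(1,2)$ and analytic coordinates $\xi=X+O(3)$, $\zeta=Y+O(3)$ at $q$ in which $\G$ is given by $\xi\,d\zeta-\lambda\zeta\,d\xi$.
\end{lemma}

\begin{proof}
By Jouanolou's theorem \cite{J}, the foliations of degree two having an invariant algebraic curve lie in a countable union of proper algebraic subsets of the space of coefficients. This union cuts the space of real coefficients in a set of measure zero. For real coefficients close to those of $X\partial_X+\frac32Y\partial_Y$, there is a singular point near $q$ whose eigenvalue ratio $\lambda\in(1,2)$ is a non-constant real analytic function of the coefficients. So we can choose such a foliation $\G_0$ with $\lambda$ irrational and without invariant algebraic curves.

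By Poincar\'e's theorem there is a local biholomorphism $\phi$, from $(\C^2,0)$ to a neighborhood of that singular point, such that $\phi^*\G_0$ is linear and diagonal. Let $\Psi$ be the sum of the $2$-jet of $\phi$ and of $(X^3,Y^3)$. It extends to a finite endomorphism of $\PP^2$, so $\G=\Psi^*\G_0$ has no invariant algebraic curve. Take $(\xi,\zeta)=\phi^{-1}\circ\Psi$.
\end{proof}

The separatrices of $\G$ at $q$ are graphs $X=f(Y)$ and $Y=g(X)$, where $f$ and $g$ have order at least $3$. Neither $f$ nor $g$ is identically zero, since no line is invariant.

Our example is $\F=\Phi^*\G$, where $\Phi:\C^3\dashrightarrow\PP^2$ is the dominant rational map
\[
\Phi(x,y,z)=\big[\,y(x^2+zy^4):x(y^2+zx^4):(x+zy^2+y^3)(y+zx^2+x^3)\,\big].
\]
For $\kappa\ge1$, put
\[
\Omega_\kappa=\{(x,y,z):\ 0<|y|^2\le\kappa|x|,\ \ |x|^2\le\kappa|y|\}.
\]
When $(x,y,z)\to0$ in $\Omega_\kappa$, each sum in parentheses in the definition of $\Phi$ is equivalent to its first term. Since $|y|^3=o(|x|)$ and $|x|^3=o(|y|)$ there, we get
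\begin{equation}\label{horn}
\xi\circ\Phi=x\,(1+o(1)),\qquad \zeta\circ\Phi=y\,(1+o(1)).
\end{equation}
Thus in $\Omega_\kappa$ the foliation $\F$ resembles the product of a node and the $z$-axis. The map is designed to destroy the two invariant planes of this product. The next lemma does this in a local model.

\begin{lemma}\label{model}
Let $u,a,b,c$ be holomorphic germs vanishing at $0\in\C^3$, any three of which form a system of coordinates. Put $\Theta=[u^2a:ub:c]$. Let $S\ne\{u=0\}$ be an irreducible germ of surface such that $\Theta|_S$ has a limit at $0$. Then the limit is $q$, and $\Theta(S)$ lies in neither separatrix of $\G$ at $q$.
\end{lemma}

\begin{proof}
The estimates below are obtained on the dense subset $\{u\ne0\}$ of $S$, and they extend to $S$ by continuity. Recall that $S$ cuts every surface through $0$ in a set of positive dimension.

If the first coordinate of the limit is non-zero, then $b=O(ua)$ and $c=O(u^2a)$ on $S$. This forces $S\cap\{a=0\}=\{0\}$, which is impossible. If the second coordinate is non-zero, then $ua=O(b)$ and $c=O(ub)$, which forces $S\cap\{b=0\}=\{0\}$. So the limit is $q$. Then $u^2a=O(c)$ and $ub=O(c)$, and therefore $S\cap\{c=0\}$ is the curve $\{u=c=0\}$.

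Write $X=u^2a/c$ and $Y=ub/c$. If $Y=g(X)$ on $S$, then $b=O(ua)$. This is impossible, because $b$ does not vanish identically on $\{u=c=0\}$.

Suppose that $X=f(Y)$ on $S$. From $X=O(Y)$ and $X=O(Y^2)$ we get $ua=O(b)$ and $ac=O(b^2)$. Hence $S\cap\{b=0\}$ is the curve $\Gamma=\{a=b=0\}$. At the points of $\Gamma\setminus\{0\}$ the map $\Theta$ is a submersion. There, $S$ coincides with the smooth surface $\{X=f(Y)\}$, which is transverse to $\{b=0\}$. So a reduced equation of $S$ restricts on $\{b=0\}$ to the product of $a$ and a unit. It follows that $S$ is smooth, with coordinates $(u,b)$.

On $S$, the bounded function $Y=ub/c$ is then holomorphic. The function $c|_S$ restricts to a coordinate on $\Gamma$, so it is irreducible and prime to $b$. Hence it is the product of $u$ and a unit. Up to units we obtain $X=ua$ and $Y=b$ on $S$. Restricting the equation $X=f(Y)$ to $S\cap\{u=0\}$ gives $f\equiv0$, a contradiction.
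\end{proof}

\begin{proof}[Proof of Theorem \ref{thmII}]
\underline{Part 1}: \emph{there is no invariant surface.}
Let $S$ be an irreducible germ of invariant surface at $0$. Choose a desingularization $S'\to S$ on which $\Phi$ induces a holomorphic map $\varphi:S'\to\PP^2$. This map is tangent to $\G$, and the fiber of $S'$ over $0$ is compact and connected. A curve of this fiber not contracted by $\varphi$ would be mapped onto an invariant algebraic curve. So $\varphi$ is constant on the fiber, and $\Phi|_S$ has a limit at $0$.

If this limit is $q$, then one of the functions $\xi\circ\varphi$ and $\zeta\circ\varphi$ is identically zero. Indeed, otherwise their orders along a generic curve through a point of the fiber would be positive integers with ratio $\lambda$. Thus:
\begin{equation}\label{limit}
\parbox{0.82\textwidth}{$\Phi|_S$ has a limit at $0$, and if it is $q$, then $\Phi(S)$ lies in a separatrix of $\G$ at $q$.}
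\end{equation}

Take a sequence of points of $S\setminus\{x=y=0\}$ tending to $0$. By \eqref{horn} and \eqref{limit}, no subsequence lies in a fixed $\Omega_\kappa$. Hence, along a subsequence, either $x/y^2\to0$ or $y/x^2\to0$.

In the first case, substitute $x=su^2$ and $y=u$. In the coordinates $(s,u,z)$, the preimage of $S$ has an irreducible component at the origin other than $\{u=0\}$. After division by $u^3$, the map $\Phi$ becomes $[u^2a:ub:c]$, where
\[
a=z+s^2,\qquad b=s(1+zs^4u^6),\qquad c=(s+z+u)(1+zs^2u^3+s^3u^5).
\]
Any three of $u,a,b,c$ form a system of coordinates. So Lemma \ref{model} contradicts \eqref{limit}. The second case follows by exchanging $(x,X,f)$ and $(y,Y,g)$.

\medskip
\noindent\underline{Part 2}: \emph{the non-pointed leaves.}
Let $\Gamma$ be the $z$-axis. By \eqref{horn}, for a small ball $U$ the function
\[
H=\frac{|\zeta\circ\Phi|}{|\xi\circ\Phi|^\lambda}
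\]
is continuous on $\Omega_1\cap U$ and satisfies
\begin{equation}\label{compare}
\tfrac12\,|y|/|x|^\lambda\le H\le2\,|y|/|x|^\lambda .
\end{equation}
It is locally constant along the leaves of $\F$ in the interior of $\Omega_1\cap U$. Put
\[
\Sigma=\{p\in\Omega_1\cap U:\ \tfrac12\le H(p)\le4\}.
\]
This set is closed in $U\setminus\Gamma$. On the two parts $|x|=|y|^2$ and $|y|=|x|^2$ of the boundary of $\Omega_1$, the quotient $|y|/|x|^\lambda$ equals $|y|^{1-2\lambda}$ and $|x|^{2-\lambda}$. These tend to $\infty$ and to $0$, since $1<\lambda<2$. After shrinking $U$, the set $\Sigma$ therefore lies in the interior of $\Omega_1$, and it contains $U\cap\{|x|^\lambda<|y|<2|x|^\lambda\}$.

No punctured germ of analytic curve centered at a point of $\Gamma$ lies in $\Sigma$. Indeed, if $x$ and $y$ had orders $m$ and $n$ in a parameter $t$ of the curve, then \eqref{compare} would make $|t|^{n-\lambda m}$ bounded away from $0$ and $\infty$. This is impossible, because $\lambda$ is irrational.

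Let $L$ be a leaf of $\F|_U$ meeting $\Sigma$. The complex surface $L\setminus\Gamma$ is connected, and its intersection with $\Sigma$ is both open and closed in it. So $L\setminus\Gamma\subset\Sigma$. By the previous paragraph $L$ does not meet $\Gamma$, and thus $L\subset\Sigma$. By the same paragraph, $L$ is not pointed.
\end{proof}

\end{document}
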